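# The Baur–Strassen theorem fails for second derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** All first derivatives of a polynomial with circuit size $s$ can be computed in size $O(s)$. We show that the second derivatives of an $n$-variate polynomial cannot in general be computed in size $O(s+n^2)$. Over every infinite field there are cubic forms of size $O(n^2)$ whose Hessians require size $\Omega(n^2\log n/\log\log n)$. The bound is unconditional and allows arbitrary depth, constants and divisions. Over $\mathbb C$ the gap is polynomial unless the matrix multiplication exponent is 2. The method also removes the depth restriction from the Shoup–Smolensky lower bound for multipoint evaluation and interpolation.

## 1. Introduction

Circuits have fan-in two gates $+,-,\times,\div$ and may use arbitrary field constants. We write $\operatorname{size}(F)$ for the least number of gates needed to compute all members of a family $F$. Logarithms are to base 2.

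Reverse differentiation gives $\operatorname{size}(\nabla f)=O(\operatorname{size}(f))$ [1]. Iterating it computes the Hessian of an $n$-variate $f$ in size $O(n\cdot\operatorname{size}(f))$. Whether the first-order theorem has a second-order analogue is a standard open question; see the surveys [3, 13]. Allowing for the number of outputs, it reads:

> **Question.** Is $\operatorname{size}(\operatorname{Hess} f)=O(\operatorname{size}(f)+n^2)$ for every polynomial $f$ in $n$ variables?

### Previous results

The known obstructions concern a stronger assertion, the *block version*. There $f$ may have any number of further variables, and only an $n\times n$ block of the Hessian is requested.

- A block of the Hessian of $u^{\mathsf T}BCv$ is $BC$. So the block version implies $O(n^2)$ matrix multiplication, and fails if the exponent $\omega$ exceeds 2.
- Martens, Sutskever and Swersky [9, §6] use a reduction from matrix multiplication to obtain a lower bound in bounded depth.
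- Recent work, described and extended by Tomar [16], gives $\Omega(N\sqrt{\log N})$ lower bounds in unbounded depth for Fourier and Walsh–Hadamard transforms. It relies on a preprint about the asymptotic spectrum of tensors. Applied to $u^{\mathsf T}HXHv$, with $H$ the Walsh–Hadamard matrix, it gives a gap of $\sqrt{\log n}$ for the block version.

These examples have $\Theta(n^2)$ variables. If the matrices are made constant, the Hessian becomes constant and costs nothing. So they do not answer the Question. To my knowledge, no unbounded ratio $\operatorname{size}(\operatorname{Hess}f)/(\operatorname{size}(f)+n^2)$ was known.

### New results

**Theorem 1.** Let $k$ be an infinite field and fix $d\ge2$. For every large $n$ there is a multilinear form $f\in k[x_1,\dots,x_n]$ of degree $d+1$ with a division-free circuit of size $O(n^d)$, such that every circuit computing all its partial derivatives of order $d$ has size
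$$\Omega\!\left(n^d\,\frac{\log n}{\log\log n}\right).$$
The lower bound holds for circuits over any extension of $k$.

The case $d=2$ answers the Question negatively. More generally, a bound $O(\operatorname{size}(f)+n^d)$ for the derivatives of order $d\ge1$ holds only when $d=1$.

The next theorem transfers any lower bound on $\omega$ to the Question itself, although the constants are free.

**Theorem 2.** Let $\omega$ be the exponent of matrix multiplication over $\mathbb C$, and let $\delta=3(\omega-2)/(\omega+3)$. For every large $n$ there is a complex trilinear form in at most $3n$ variables, of size $O(n^2)$, whose Hessian requires size $\Omega(n^{2+\delta}/\log n)$.

A recent preprint proves $\omega\le9/4$ [10], and the value $\omega=9/4$ gives $\delta=1/7$. Neither theorem assumes any lower bound on $\omega$.

Finally, let $V(a)=(a_i^j)_{1\le i\le n,\,0\le j<n}$ be the Vandermonde matrix. Consider evaluation and interpolation at *fixed* points $a_i$, where all precomputation on the points is free. Strassen's degree bound [14] applies only when the points are inputs. For suitable fixed points, Shoup and Smolensky [12] proved that depth $\Delta$ requires size
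$$\Omega\big(n\log n/\log(2+\Delta/\log n)\big).$$
This is only linear when $\Delta=n^{\Omega(1)}$. In unbounded depth, the best bound I know is the one above, $\Omega(n\sqrt{\log n})$ at roots of unity.

**Theorem 3.** Let $k$ be infinite. For all $a$ in a nonempty Zariski-open subset of $k^n$, multiplying a vector by $V(a)$, by $V(a)^{-1}$, or by either transpose requires
$$\left(\tfrac19-o(1)\right)\frac{n\log n}{\log\log n}$$
gates, at any depth. Over $\mathbb C$ the same holds when $a_i$ is the positive $n$-th root of the $i$-th prime.

### The idea

A related viewpoint is the analysis of reverse differentiation by Cockett, Cruttwell, Gallagher, Lemay, MacAdam, Plotkin and Pronk [5]. A derivative is a linear map *in a context*, and the reverse derivative is its dagger, or transpose, with the context held fixed. They recover the forward derivative by taking the reverse derivative twice.

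Our argument parallels this viewpoint in three ways.

First, we treat the context as a field of scalars. Every circuit then becomes a sparse linear system, and this description is invariant under the dagger (§2).

Second, the hard instance can be described in these terms. Consider
$$f(u,v,w)=\sum_{c=1}^q w_c\,u^{\mathsf T}M_c\,v,\qquad q\approx\log n.$$
The dagger exchanges $u$ and $v$ in the context $w$, which is cheap. The Hessian instead makes the context the input, since it contains the linear map $w\mapsto\sum_c w_cM_c$. This map has very few inputs, and we prove a depth-independent lower bound for such maps (§3). We then construct matrices $M_c$ that meet its hypothesis but can each be applied in size $O(n^2/\log n)$ (§4).

Third, for Theorem 2 we let the scalars vary and differentiate the linear system twice (§6).

## 2. Derivatives as sparse linear systems

A **presentation of size $s$** of $A\in K^{N\times q}$ is an identity
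$$A=RP^{-1}S.$$
Here $P$ is an invertible matrix over $K$ with at most $s$ nonzero entries. Each row of $R$ and each column of $S$ is a standard basis vector.

The order of $P$ is at most $s$. The **pattern** of the presentation consists of $R$, $S$ and the support of $P$. For given $N,q,s$ there are finitely many patterns.

The following facts are classical.

**Lemma 4.**

(a) Suppose a circuit of size $s$ over $K$ computes a vector $F(x,w)$, where $w=(w_1,\dots,w_q)$. Then $\partial F/\partial w$ has a presentation of size $3s+q+1$ over $K(x,w)$. If this matrix is constant and $K$ is infinite, it has such a presentation over $K$.

(b) If $A$ has a presentation of size $s$, so do its transpose and its submatrices. If $A$ is invertible of order $n$, then $A^{-1}$ has a presentation of size $s+2n$.

*Proof.* (a) Let $Z$ have one row $\partial z/\partial w$ for each $z$ that is an input $w_c$ or a gate. Add one zero row, representing all constants and all variables $x$. By the chain rule, the row of a gate is a $K(x,w)$-linear combination of at most two earlier rows.

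Hence $PZ=S$, where $P$ is unit lower triangular with at most $3s+q+1$ nonzero entries, and $S$ marks the inputs $w_c$. Let $R$ select the outputs. For the last assertion, substitute a point at which all entries of $P$ are defined.

(b) We have $A^{\mathsf T}=S^{\mathsf T}(P^{\mathsf T})^{-1}R^{\mathsf T}$. For submatrices, delete rows of $R$ and columns of $S$. Finally, in
$$\begin{pmatrix}P&S\\-R&0\end{pmatrix}$$
the Schur complement of $P$ is $A$. So the lower right block of the inverse is $A^{-1}$. ∎

## 3. A lower bound for matrices with few columns

Let $A$ be an $N\times q$ matrix over an extension of $k$. For $I\subseteq[N]\times[q]$, put $A_I=\prod_{(i,c)\in I}A_{ic}$. Define
$$\Gamma_k(A)=\dim_k\operatorname{span}_k\{A_I: I\subseteq[N]\times[q]\}.$$

This is a version of the Shoup–Smolensky dimension [12]. Their upper bound uses the degree of the entries as polynomials in the circuit constants, and that degree grows with the depth. We work instead with the bilinear equations $PZ=S$. The following count is an elementary substitute for the bihomogeneous Bézout theorem combined with Hilbert function bounds such as Chardin's [4].

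Given a pattern, let $P(y)$ have distinct indeterminates on its support. Then $\det P(y)\neq0$. Put $\Phi=RP(y)^{-1}S$.

**Lemma 5.** For every pattern of size $s$ of an $N\times q$ matrix, and every field $k$,
$$\Gamma_k(\Phi)\le e^s\binom{Nq^2+s}{s}.$$

*Proof.* Let $\nu\le s$ be the order of $P$. Put $\mu=\nu q$, $D=Nq$ and $T=qD$. Let $Z$ be a $\nu\times q$ matrix of new indeterminates, and let $E_1,\dots,E_\mu$ be the entries of $P(y)Z-S$.

Over $k(y)$, passing from $Z$ to $E$ is an invertible affine change of variables. The point $E=0$ corresponds to $Z_0=P(y)^{-1}S$.

Let $h=\Gamma_k(\Phi)$. Every entry of $\Phi$ is an entry of $Z_0$. So there are monomials $g_1,\dots,g_h$ in $Z$, of degree at most $D$, whose values at $Z_0$ are linearly independent over $k$.

We claim that the polynomials
$$g_iE^\alpha\in k[y,Z],\qquad 1\le i\le h,\quad \alpha\in\mathbb N^\mu,\quad|\alpha|\le T,$$
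are linearly independent over $k$. Suppose $\sum c_{i\alpha}g_iE^\alpha=0$ is a nontrivial relation. Choose $\alpha$ of least total degree with some $c_{i\alpha}\ne0$. Expand the relation in $k(y)[E]$. The coefficient of $E^\alpha$ is $\sum_i c_{i\alpha}g_i(Z_0)$, which is nonzero. This contradiction proves the claim.

Each $g_iE^\alpha$ has degree at most $T$ in $y$ and at most $T+D$ in $Z$. Therefore
$$h\binom{T+\mu}{\mu}\le\binom{T+s}{s}\binom{T+D+\mu}{\mu}.$$
The lemma follows because
$$\frac{\binom{T+D+\mu}{\mu}}{\binom{T+\mu}{\mu}}
=\prod_{j=1}^{\mu}\Big(1+\frac D{T+j}\Big)\le\Big(1+\frac1q\Big)^{\nu q}\le e^s.\qquad∎$$

**Proposition 6.** Fix $0<\eta\le1$. Let $q$ be sufficiently large in terms of $\eta$, and put
$$s_0=\frac{\eta Nq}{3\log q}.$$
Let $A$ be an $N\times q$ matrix over a field $K\supseteq k$ with $\Gamma_k(A)\ge2^{\eta Nq}$.

(a) $A$ has no presentation of size at most $s_0$ over any extension of $K$.

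(b) Suppose the entries of $A=A(t)$ are polynomials over $k$ in variables $t$. Then there is a nonzero $Q\in k[t]$ with the following property. For every $k$-point $a$ with $Q(a)\ne0$, the matrix $A(a)$ has no presentation of size at most $s_0$ over any extension of $k$.

*Proof.* The bound in Lemma 5 is at most $\big(e^2(1+Nq^2/s)\big)^s$, which increases with $s$. For $s\le s_0$ and large $q$, it is therefore at most
$$\big(e^2(1+3q\log q/\eta)\big)^{s_0}\le q^{2s_0}<2^{\eta Nq}.$$

Fix a family $\mathcal I$ of at least $2^{\eta Nq}$ sets such that the $A_I$, $I\in\mathcal I$, are linearly independent over $k$. For each pattern of size at most $s_0$, Lemma 5 gives a nontrivial relation
$$\sum_{I\in\mathcal I}c_I\Phi_I=0,\qquad c_I\in k.$$
This is an identity in $k[y,1/\det P(y)]$. It therefore holds for every matrix presented with that pattern over an extension of $k$. It fails for $A$, which proves (a).

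For (b), let $Q$ be the product of the nonzero polynomials $\sum_I c_IA(t)_I$ over the finitely many patterns. ∎

## 4. A cheap matrix with large dimension

Take a directed acyclic graph with $r$ sources and $r$ sinks, and put an indeterminate $y_e$ on each edge. Its **path matrix** $M(y)$ has entries
$$M_{ab}=\sum_{\pi:\,a\to b}\ \prod_{e\in\pi}y_e,$$
summed over the paths from source $a$ to sink $b$. Propagating values back from the sinks computes $M(y)v$ with at most two gates per edge.

**Proposition 7.** Let $L$ be a sufficiently large prime, and put
$$m=\lfloor L^2\log L/200\rfloor,\qquad r=m^2.$$
There is such a graph with $O(r^2/\log r)$ edges whose path matrix satisfies $\Gamma_k(M)\ge2^{r^2/8}$ over every field $k$.

The construction combines random coin weighing (Erdős and Rényi [7]), straight lines as unique shortest paths (as in Coppersmith and Elkin [6]), and Hesse's alternating product of graphs [8].

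### Step 1: weighing along lines

Let $\Lambda=\{0,\dots,m-1\}^2$. For $p=(i,j)\in\Lambda$ and $0\le\ell\le L$, define the *position*
$$\lambda_\ell(p)=(L-\ell)i+\ell j\in\{0,\dots,Lm-1\}.$$
We will choose bits $b_\ell(p)$, with $b_0(p)=b_L(p)=0$. Put
$$z_\ell(p)=(\ell,\lambda_\ell(p),b_\ell(p)).$$
The **load** of $X\subseteq\Lambda$ is the list of the numbers $|\{p\in X:z_\ell(p)=z\}|$, for all $1\le\ell\le L-1$ and all triples $z$.

**Claim.** For some choice of bits, there is a family $\mathcal C$ of at least $2^{m^2/8}$ subsets of $\Lambda$ with pairwise distinct loads.

*Proof.* A Hamming ball of radius $m^2/4$ in $\{0,1\}^\Lambda$ has at most $2^{H(1/4)m^2}\le2^{7m^2/8}$ points, where $H$ is the binary entropy. A greedy choice gives a family $\mathcal C$ of at least $2^{m^2/8}$ sets whose pairwise symmetric differences have size at least $m^2/4$.

Choose the bits for $1\le\ell\le L-1$ independently and uniformly. Fix distinct $X,X'\in\mathcal C$.

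Call a fibre of $\lambda_\ell$ a *line* of level $\ell$. Each level has at most $Lm$ lines. Let $1\le\ell\le L-1$. Since $L$ is prime, two points on a line differ by an integer multiple of $(\ell,\ell-L)$. So a line has at most $1+2m/L\le3m/L$ points.

Call a line *heavy* if it contains at least $m/(8L)$ points of $X\triangle X'$. The other lines of a level contain at most $m^2/8$ such points in total. So each of these levels has at least
$$\frac{m^2/8}{3m/L}=\frac{Lm}{24}$$
heavy lines.

If $X$ and $X'$ have the same load, then on every line of level $\ell$,
$$\sum_{p\in\text{line}}\big(\mathbf 1_X(p)-\mathbf 1_{X'}(p)\big)\,b_\ell(p)=0.$$
A signed sum of $t$ fair bits is a shifted binomial variable, so it vanishes with probability at most $t^{-1/2}$. On a heavy line, $t\ge m/(8L)\ge L$ when $L$ is large.

Different lines, on the same level or on different levels, use disjoint sets of bits. The probability of equal loads is therefore at most
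$$L^{-(L-1)Lm/48}\le2^{-mL^2\log L/96}\le 2^{-200m^2/96}<4^{-m^2}.$$
There are fewer than $4^{m^2}$ pairs $X,X'$, so a union bound proves the claim. ∎

### Step 2: unique shortest paths

Fix such bits. Let $G_0$ be the layered graph with vertices $z_\ell(p)$ and edges
$$e_\ell(p):z_{\ell-1}(p)\to z_\ell(p),\qquad p\in\Lambda,\quad1\le\ell\le L.$$

The positions $\lambda_{\ell-1}(p)$ and $\lambda_\ell(p)$ determine $p=(i,j)$. Indeed, their difference is $j-i$, and $Li=\lambda_\ell(p)-\ell(j-i)$. In particular the edges $e_\ell(p)$ are distinct.

Each level has at most $2Lm$ vertices, and consecutive levels are joined by $m^2$ edges. Levels $0$ and $L$ have $m$ vertices each, indexed by $i$ and by $j$ respectively.

Give each edge a weight equal to the square of its change in position. Let $\pi_p$ be the path $e_1(p),\dots,e_L(p)$. It is the unique path of least weight between its endpoints. To see this, note that the $L$ increments of any such path sum to $L(j-i)$. By strict convexity, the sum of their squares is least only when all of them equal $j-i$. This fixes the positions, and the positions fix the edges.

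### Step 3: the alternating product

The vertices of $G$ are the pairs of vertices of $G_0$ with levels $(\ell,\ell)$ or $(\ell,\ell-1)$. An edge of $G$ moves one coordinate along an edge of $G_0$ and inherits its weight. The coordinates move alternately, following
$$(\ell-1,\ell-1)\to(\ell,\ell-1)\to(\ell,\ell).$$

There are $r=m^2$ sources, at levels $(0,0)$, and $r$ sinks, at levels $(L,L)$. The number of edges is at most
$$2L\cdot m^2\cdot2Lm=4r^2\cdot\frac{L^2}{m}=O(r^2/\log r).$$

Source–sink pairs of $G$ correspond to pairs $(p,p')\in\Lambda^2$. A source–sink path in $G$ is a pair of paths in $G_0$, and the weights add. So the unique lightest path for $(p,p')$ is $(\pi_p,\pi_{p'})$.

Give $y_e$ the weight of $e$. For each $I\subseteq\Lambda^2$, the product $M_I$ then has a unique monomial of least weight, with coefficient 1.

Consider the edge of $G$ that moves the first coordinate along $e_{\ell+1}(p)$ while the second stays at a vertex $z$ of level $\ell$. Its exponent in this monomial is
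$$|\{p':(p,p')\in I,\ z_\ell(p')=z\}|.$$
Thus the monomial determines the load of every section $I_p=\{p':(p,p')\in I\}$.

Restrict to the sets $I$ all of whose sections lie in $\mathcal C$. There are at least $(2^{m^2/8})^{m^2}=2^{r^2/8}$ of them, and their lightest monomials are distinct.

The corresponding $M_I$ are linearly independent. In a nontrivial linear combination, take a term whose lightest monomial has least weight. That monomial occurs in no other term, so it cannot cancel. This proves Proposition 7. ∎

## 5. Proofs of Theorems 1 and 3

**Proof of Theorem 1.** By Bertrand's postulate, we can choose $L$ in Proposition 7 so that $r=\Theta(n)$ and $dr+q\le n$, where $q=\lceil\log r\rceil$.

Use $d$ vectors of $r$ variables, $u,v,x^{(1)},\dots,x^{(d-2)}$, and further variables $w_1,\dots,w_q$. For $\alpha\in[r]^{d-2}$, put $x_\alpha=\prod_jx^{(j)}_{\alpha_j}$. When $d=2$ there is one $\alpha$, and $x_\alpha=1$.

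Take disjoint copies $y^{c,\alpha}$ of the edge indeterminates, and define
$$f_y=\sum_{c=1}^q\ \sum_{\alpha\in[r]^{d-2}}w_c\,x_\alpha\;u^{\mathsf T}M(y^{c,\alpha})\,v.$$
For every assignment of constants to $y$, this multilinear form has a division-free circuit of size
$$O\big(q\,r^{d-2}\cdot r^2/\log r\big)=O(n^d).$$

Differentiate once in $u_a$, once in $v_b$, and once in each variable of $x_\alpha$. The result is
$$\sum_{c=1}^q M_{ab}(y^{c,\alpha})\,w_c.$$
These $N=r^d$ derivatives form the vector $A(y)w$ for an $N\times q$ matrix $A(y)$.

The entries of $A(y)$ are those of $qr^{d-2}$ copies of $M$ on disjoint sets of variables. Products of linearly independent families in disjoint variables are linearly independent. Hence
$$\Gamma_k(A(y))\ge\big(2^{r^2/8}\big)^{qr^{d-2}}=2^{Nq/8}.$$

Apply Proposition 6(b) with $\eta=1/8$. Since $k$ is infinite, there is a $k$-point $y_0$ with $Q(y_0)\ne0$. Put $f=f_{y_0}$.

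Suppose a circuit of size $s$ over an extension of $k$ computes the derivatives of $f$ of order $d$. By Lemma 4(a), $A(y_0)$ has a presentation of size $3s+q+1$ over an extension of $k$. Therefore
$$3s+q+1>\frac{r^d\,q}{24\log q},$$
and so $s=\Omega(n^d\log n/\log\log n)$. ∎

For $d=2$, the same proof gives two further statements.

- **Jacobians.** The bilinear map $(w,v)\mapsto\sum_cw_cM(y_0^c)v$ has at most $n$ inputs and outputs, and size $O(n^2)$. Its Jacobian requires size $\Omega(n^2\log n/\log\log n)$.
- **All fields.** Keep $y$ as variables and use Proposition 6(a). Then the block version fails by a factor $\Omega(\log n/\log\log n)$ over every field, including finite fields.

**Proof of Theorem 3.** Let $q=\lfloor\log n\rfloor$, and let
$$A(t)=\big(t_i^{2^c}\big)_{1\le i\le n,\ 0\le c<q}.$$
This is a submatrix of $V(t)$. By uniqueness of binary expansions, the products $A(t)_I$ are the $2^{nq}$ distinct monomials with all exponents below $2^q$. So Proposition 6(b) applies with $N=n$ and $\eta=1$. Take $a$ with $Q(a)\det V(a)\neq0$.

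By Lemma 4, a circuit of size $s$ for any of the four maps gives a presentation of $A(a)$ of size $3s+3n+1$. Thus
$$3s+3n+1>\frac{nq}{3\log q},$$
which is the stated bound.

Now let the $a_i$ be the positive $n$-th roots of distinct primes. By Besicovitch's theorem [2], the numbers $\prod_i a_i^{e_i}$ with $0\le e_i<n$ are linearly independent over $\mathbb Q$. Since $2^q\le n$, we get $\Gamma_{\mathbb Q}(A(a))=2^{nq}$, and Proposition 6(a) gives the same inequality. ∎

## 6. Proof of Theorem 2

We use Schönhage's asymptotic sum inequality [11] in the following form. For $n\ge2$, the bilinear map consisting of $q$ independent products of an $n\times p$ matrix by a $p\times n$ matrix has tensor rank at least $q(n^2p)^{\omega/3}$.

Extracting a rank bound from second-order terms goes back to Strassen [15]. The difficulty here is that the circuit constants may depend arbitrarily on the matrices.

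Put $q=\lceil n^\delta\rceil$ and $p=\lfloor n/q\rfloor$, noting that $0\le\delta\le1/2$. For constant matrices $B_c\in\mathbb C^{n\times p}$ and $C_c\in\mathbb C^{p\times n}$, let
$$f_{B,C}=\sum_{c=1}^qw_c\,u^{\mathsf T}B_cC_c\,v.$$
This form has at most $3n$ variables and size $O(npq)=O(n^2)$.

Let $s$ be the maximum of $\operatorname{size}(\operatorname{Hess}f_{B,C})$ over all $B,C$, and put $\sigma=3s+q+1$. Let $A(B,C)$ be the $n^2\times q$ matrix whose $c$-th column lists the entries of $B_cC_c$. By Lemma 4(a), every $A(B,C)$ has a presentation of size $\sigma$ over $\mathbb C$.

If $\sigma>qn^2/2$, the theorem follows. So assume $\sigma\le qn^2/2$.

**A holomorphic family of presentations.** For each pattern, consider the variety
$$\{(y,B,C):\det P(y)\ne0,\ \ RP(y)^{-1}S=A(B,C)\}.$$
The projections of these finitely many varieties cover the space of pairs $(B,C)$. So some irreducible component of one of them dominates that space.

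By generic smoothness and the implicit function theorem, its projection has a local holomorphic section. Thus, on a small open set,
$$A(B,C)=R\,P(B,C)^{-1}S,$$
where $P(B,C)$ is holomorphic and supported on a fixed set of at most $\sigma$ positions.

**Differentiating twice.** At a fixed point of this open set, differentiate in a direction $\beta$ for $B$ and a direction $\gamma$ for $C$. The left side becomes
$$\mathcal T(\beta,\gamma)=(\beta_c\gamma_c)_{c=1}^q\in U:=(\mathbb C^{n\times n})^q.$$
Write $J=P^{-1}$ at the chosen point, and use subscripts for directional derivatives. Then
$$\mathcal T(\beta,\gamma)=RJP_\beta JP_\gamma JS+RJP_\gamma JP_\beta JS-RJP_{\beta\gamma}JS.$$

The matrix $P_\beta$ has at most $\sigma$ nonzero entries, each linear in $\beta$. The matrix $JP_\gamma JS$ has $q$ columns, and its entries are linear in $\gamma$. So the first term has tensor rank at most $\sigma q$. The same holds for the second term.

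Since $P_{\beta\gamma}$ has the same fixed support, the third term takes values in a fixed subspace $W\subseteq U$ with
$$\dim W\le\sigma\le\tfrac12\dim U.$$
Hence $\mathcal T$ modulo $W$ has rank at most $2\sigma q$.

**Removing $W$.** Let $\mathcal G$ be the compact group acting on $U$ by permuting the $q$ components and by multiplying each component on both sides by its own unitary matrices. The components are pairwise non-isomorphic irreducible representations of the unitary factors, and they are permuted transitively. So $U$ is irreducible.

For $g\in\mathcal G$, the map $g^{-1}\mathcal T$ arises from $\mathcal T$ by invertible linear changes of $\beta$ and $\gamma$. So $\mathcal T$ modulo $gW$ also has rank at most $2\sigma q$.

Let $\Pi_X$ denote orthogonal projection onto $X$. By Schur's lemma, the average of $\Pi_{gW}$ over $\mathcal G$ is the scalar $\dim W/\dim U$. For any subspace $W'$,
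$$\dim(W'\cap gW)\le\operatorname{tr}(\Pi_{W'}\Pi_{gW}),$$
and the right side has average at most $\frac12\dim W'$. So some $g$ satisfies $\dim(W'\cap gW)\le\frac12\dim W'$.

Starting from $W'=U$, we obtain $t=\lfloor\log(qn^2)\rfloor+1$ translates $g_iW$ with zero intersection. The map $U\to\bigoplus_iU/g_iW$ is then injective, so it has a linear left inverse. Consequently $\mathcal T$ has rank at most $2\sigma qt$.

Schönhage's inequality now gives
$$\sigma\ge\frac{(n^2p)^{\omega/3}}{2t}=\Omega\!\left(\frac{n^{(3-\delta)\omega/3}}{\log n}\right).$$
By the choice of $\delta$, we have $(3-\delta)\omega/3=2+\delta$. Since $s=(\sigma-q-1)/3$, the theorem follows. ∎

## 7. Scope

The coefficients in Theorem 1 are generic field elements, and Theorem 2 is an existence statement. This suffices to answer the Question, but it gives no lower bound for an explicit cubic form. The Question remains open over a fixed finite field when all variables are counted.

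Proposition 7 shows that the factor $\log q$ in Proposition 6 cannot be removed in general. Its matrix has $N=q=r$, dimension at least $2^{Nq/8}$, and a presentation of size $O(Nq/\log q)$. A large gap also remains between our lower bounds and the general upper bound $O(n\cdot\operatorname{size}(f))$ for Hessians.
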